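\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Int}{Int}
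\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\tr}{tr}

\title{A non-abelian convexity theorem for pairs of symmetric subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D20, 22E46, 53C35, 15A42}
\keywords{Symmetric space, double coset, moment map, convex polyhedron, Thompson's conjecture}

\begin{document}

\begin{abstract}
Let $G$ be a real semisimple Lie group, $K$ a maximal compact subgroup, and $H_1,H_2$ the identity components of the fixed point groups of two arbitrary involutions. Each orbit space $H_j\backslash G/K$ is a Weyl chamber. We show that an analytic diffeomorphism of $G/K$ transforms the map into the product of the two chambers into a linear model. If the product of the involutions is semisimple, the image of this map is a convex polyhedron. This is a non-abelian counterpart of van den Ban's convexity theorem, and it extends Thompson's conjecture from Riemannian to all semisimple symmetric spaces. As an application, we describe by Horn's inequalities the possible eigenvalues of a positive definite matrix with given symplectic eigenvalues.
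\end{abstract}

\maketitle

\section{Introduction}

In 1973, Kostant \cite{Ko} proved that the Iwasawa projection maps each $K$-orbit in a Riemannian symmetric space $G/K$ onto a convex polytope. Van den Ban \cite{V} replaced $K$ by a symmetric subgroup $H$, which need not be compact, and obtained the sum of a polytope and a cone. B\u{a}libanu and van den Ban \cite{BB} later removed a restriction on the positive system. These theorems are abelian in nature. For complex groups they can be deduced from the convexity of the moment map of a torus action, as was shown by Lu and Ratiu \cite{LR} for Kostant's theorem and by Foth and Otto \cite{FO} for van den Ban's theorem with an antilinear involution.

Kostant's theorem has a non-abelian counterpart, known as Thompson's conjecture. It says that $e^Z\in Ke^XKe^YK$ if and only if $Z\in\Ad(K)X+\Ad(K)Y$. It was proved by Klyachko \cite{Kl} for complex groups, by Alekseev, Meinrenken and Woodward \cite{AMW} for quasi-split groups, and in general by Kapovich, Leeb and Millson \cite{KLM} and by Evens and Lu \cite{EL}. The solutions form a convex polyhedral cone, by the real form of Kirwan's theorem \cite{Ki} due to O'Shea and Sjamaar \cite{OS}. The corresponding question in van den Ban's setting asks which double cosets $He^ZK$ occur in $He^XKe^YK$. We know of no earlier answer for general $G/H$.

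In this paper we answer this question, and a more general one in which both sides are allowed to be non-compact. Given two symmetric subgroups $H_1$ and $H_2$ in any relative position, we determine the image of
\[ G/K\longrightarrow H_1\backslash G/K\ \times\ H_2\backslash G/K . \]
In other words, we decide which $H_1$-orbits meet which $H_2$-orbits. The involutions need not commute, and $G$ is any real semisimple group. We show that this map is analytically equivalent to a linear model. When the product of the two involutions is semisimple, which is the generic case and is automatic for $H_2=K$, the image is a convex polyhedron. For instance, the Cartan projection of every translate $g_1Hg_2$ of a symmetric subgroup is a convex polyhedron. The Iwasawa projection arises as a limit in which $H_2$ is a maximal compact subgroup moving off to infinity. Precise statements are given in Section \ref{statement}.

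The proof uses a homotopy which shrinks the problem to the tangent space. This idea goes back to Heckman \cite{He} and Duistermaat \cite{D}, who applied it to the Iwasawa projection. Related deformations occur in \cite{AMW,EL} and in Rouvi\`ere's work on the Campbell--Hausdorff formula \cite{R}. Our main task, carried out in Section \ref{linear}, is to construct a vector field which generates the homotopy in the presence of two involutions, and to prove that it is complete although the level sets are not compact. Symplectic geometry enters in Section \ref{sympl}, where the linear model is described by moment maps on the real loci of compact and non-compact coadjoint orbits. Section \ref{matrices} contains an application to matrices.

\section{Two involutions}\label{statement}

In this section we set up the notation and state the results.

Let $G$ be a connected real semisimple Lie group with finite center, $\theta$ a Cartan involution, $K=G^\theta$, and $\fg=\fk+\fp$ the Cartan decomposition. We write $e^A=\exp A$, $g.A=\Ad(g)A$, and $o$ for the base point of $G/K$. If $\kappa$ is the Killing form, then $-\kappa(A,\theta B)$ is an inner product on $\fg$, and it defines the distance $d$ on $G/K$. Since $G/K$ is the set of Cartan involutions of $\fg$, the whole group $\Aut(\fg)$ acts on it by isometries.

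Let $\tau_1,\tau_2$ be involutions of $G$ which commute with $\theta$, but not necessarily with each other. Let $\fg=\fh_j+\fq_j$ be the decomposition into the $(+1)$- and $(-1)$-eigenspaces of $\tau_j$, and put
\[ \fh_0=\fh_1\cap\fh_2,\qquad \fq_0=\fq_1\cap\fq_2 . \]
For $j=0,1,2$ let $H_j$ be the analytic subgroup with Lie algebra $\fh_j$, and set
\[ K_j=K\cap H_j,\qquad \fk_j=\fk\cap\fh_j,\qquad \fp_j=\fp\cap\fq_j . \]
Let $\pr_j:\fg\to\fp_j$ be the orthogonal projection. The group $K_j$ is connected, and $\fk_j+\fp_j$ is the Cartan decomposition of a reductive subalgebra. We fix a closed Weyl chamber $\fc_j$ for this subalgebra in a maximal abelian subspace of $\fp_j$. For $u\in\fp_j$ the orbit $K_j.u$ meets $\fc_j$ in one point, denoted by $[u]$. The fixed point set of $\tau_j$ in $G/K$ is $H_jo$, and the common fixed point set of $\tau_1$ and $\tau_2$ is $H_0o$.

We will use Mostow's decomposition \cite{Mo}: if $\mathfrak e\subseteq\fp$ is a Lie triple system with orthogonal complement $\mathfrak f$ in $\fp$, then $(s,f)\mapsto e^se^fo$ is an analytic diffeomorphism $\mathfrak e\times\mathfrak f\to G/K$. For $j=1,2$ it allows us to define
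\[ \nu_j(e^se^fo)=f,\qquad \rho_j(e^se^fo)=[f]\qquad (s\in\fp\cap\fh_j,\ f\in\fp_j). \]
The fibers of $\rho_j:G/K\to\fc_j$ are the $H_j$-orbits, and $|\nu_j(x)|=d(x,H_jo)$. The orthogonal complement of $\fp\cap\fh_0$ in $\fp$ is
\[ \fs=\fp_1+\fp_2 , \]
so $(h,v)\mapsto he^vo$ identifies $H_0\times_{K_0}\fs$ with $G/K$.

For $g\in G$ put $\tau_2^g=\Ad(g)\tau_2\Ad(g)^{-1}$. Every involution is conjugate to one that commutes with $\theta$, so every pair of involutions is conjugate to a pair of the form $(\tau_1,\tau_2^g)$. The set we want to describe is
\begin{align*}
\Delta(g)&=\{(\rho_1(x),\rho_2(g^{-1}x)):x\in G/K\}\\
&=\{(X_1,X_2)\in\fc_1\times\fc_2:\ g\in H_1e^{X_1}Ke^{-X_2}H_2\}.
\end{align*}
It depends only on $H_1gH_2$. This double coset is called \emph{semisimple} if $\tau_2^g\tau_1$ is a semisimple automorphism of $\fg$. The semisimple double cosets are the closed ones, and their union contains an open dense subset of $G$; see \cite{Ma,Mi}. We will not need these two facts.

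\begin{theorem}\label{convex}
If $H_1gH_2$ is semisimple, then $\Delta(g)$ is a convex polyhedron, i.e.\ an intersection of finitely many closed half-spaces.
\end{theorem}

To identify $\Delta(g)$ we first bring $g$ into a normal form. Part (b) of the next lemma is essentially due to Matsuki \cite{Ma}.

\begin{lemma}\label{normal}
{\rm (a)} Two involutions $\sigma_1,\sigma_2\in\Aut(\fg)$ which generate a relatively compact group have a common fixed point $ao\in G/K$. If $\sigma_1Z=\sigma_2Z=-Z$ and $\ad Z$ is diagonalizable over $\R$, this point can be chosen so that $Z\in a.\fp$.

{\rm (b)} Every double coset $H_1gH_2$ contains an element $e^Zk$, where $k\in K$, $Z\in\fq_1\cap k.\fq_2$, and $\ad Z$ has real eigenvalues. If the double coset is semisimple, one can take $Z\in\fp$.
\end{lemma}

\begin{proof}
(a) The set $\{ao:Z\in a.\fp\}$ is non-empty, closed, geodesically convex and stable under $\sigma_1,\sigma_2$. Apply Cartan's fixed point theorem to it, taking $Z=0$ for the first claim.

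(b) The complete Jordan decomposition in $\Aut(\fg)$ gives $\tau_2^g\tau_1=e^{2\ad Y}\eta$, where $\eta$ is elliptic, $\eta Y=Y$, and $\ad Y$ has real eigenvalues. Conjugation by $\tau_1$ inverts $\tau_2^g\tau_1$, hence each of its Jordan components. Thus $\sigma=\eta\tau_1$ is an involution, $\tau_1Y=\sigma Y=-Y$, and
\[ \tau_2^g=e^{2\ad Y}\sigma=e^{\ad Y}\sigma e^{-\ad Y}. \]
So $\sigma=\tau_2^{g'}$ with $g'=e^{-Y}g$. By (a), $\tau_1$ and $\sigma$ have a common fixed point $h_1o=g'h_2^{-1}o$ with $h_j\in H_j$. Then $g'=h_1kh_2$ with $k\in K$, and $g=h_1e^Zkh_2$ with $Z=h_1^{-1}.Y\in\fq_1\cap k.\fq_2$. In the semisimple case $\ad Y$ is diagonalizable, and (a) allows us to assume $Y\in h_1.\fp$.
\end{proof}

We may replace $\tau_2$ by $\tau_2^k$ and $\fc_2$ by $k.\fc_2$. It is therefore enough to consider $g=e^Z$ with $Z$ as in the following theorem, which covers all double cosets.

\begin{theorem}\label{lin}
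Let $Z\in\fq_0$ be such that $\ad Z$ has real eigenvalues. There is an analytic diffeomorphism $\Psi$ of $G/K$ such that, for all $x=he^vo$ with $h\in H_0$ and $v\in\fs$,
\begin{equation}\label{model}
\rho_1(\Psi(x))=[\pr_1v],\qquad \rho_2(e^{-Z}\Psi(x))=[\pr_2(v-h^{-1}.Z)] .
\end{equation}
For $X_1\in\fp_1$ and $X_2\in\fp_2$, one has $e^Z\in H_1e^{X_1}Ke^{-X_2}H_2$ if and only if
\begin{equation}\label{criterion}
\pr_0(K_1.X_1-K_2.X_2)\ \cap\ \pr_0(H_0.Z)\neq\emptyset .
\end{equation}
\end{theorem}

The case $\tau_2=\theta$ is Thompson's conjecture for $G/H$.

\begin{cor}\label{horn}
Let $\tau$ be an involution commuting with $\theta$, with eigenspace decomposition $\fg=\fh+\fq$, and let $H$ be the identity component of $G^\tau$.
\begin{enumerate}
\item For $X,Z\in\fp\cap\fq$ and $Y\in\fp$,
\[ e^Z\in He^XKe^YK\iff Z\in(K\cap H).X+\pr_{\fp\cap\fq}(K.Y). \]
The solutions $(X,Y,Z)$ with $X,Y,Z$ in the respective closed Weyl chambers form a convex polyhedral cone.
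\item For all $g_1,g_2\in G$, the Cartan projection of $g_1Hg_2$ is a convex polyhedron.
\end{enumerate}
\end{cor}

\begin{remark}\
\begin{itemize}
\item For $\tau=\theta$, Corollary \ref{horn}(1) is the theorem of \cite{KLM,EL}.
\item Let $\tau_2=\theta$, and let $\mu:G/K\to A$ be the projection defined by an Iwasawa decomposition $G=NAK$. Take for $\fc_2$ the negative chamber, and let $Y$ be an interior point of it. Since $e^{sY}ne^{-sY}\to1$ for $n\in N$, we have $\rho_2(e^{sY}x)-sY\to\log\mu(x)$ as $s\to\infty$. The map studied in \cite{V,BB,FO} is thus a limit of ours.
\item If $G$ is complex and both involutions are antilinear, then $\fp_j=i\fk_j$ and $\fq_0=i\fh_0$. In this case \eqref{criterion} says that the moment map of $K_0$ on a product of three coadjoint orbits has a zero.
\item Let $\tau_1=\tau_2$ be the reflection of the hyperbolic plane in a geodesic, so that $\rho_1=\rho_2$ is the signed distance from it. For $Z\ne0$ the set $\Delta(e^Z)$ is a half-plane. It is closed if $Z$ is semisimple, and open if $Z$ is nilpotent. Hence the hypothesis of Theorem \ref{convex} cannot be omitted.
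\end{itemize}
\end{remark}

\section{Linearization}\label{linear}

This section is devoted to the proof of Theorem \ref{lin}. We let $Z$ vary, and look for a motion of a point $x\in G/K$ which dilates $\rho_1(x)$ and $\rho_2(e^{-Z}x)$ at the same rate as $Z$.

The automorphism $\epsilon=\tau_2\tau_1$ is orthogonal, and its fixed point algebra is $\fg_0=\fh_0+\fq_0$. Let $\fg'$ be the orthogonal complement of $\fg_0$. For $W\in\fq_0$ the operator $\ad W$ commutes with $\epsilon$, so it preserves $\fg_0$ and $\fg'$. We put
\[ \gamma_W=\tau_2^{\exp W}\tau_1=e^{2\ad W}\epsilon . \]
Choose $0<\delta<\pi/2$ such that $|\arg\zeta|\geq2\delta$ for all eigenvalues $\zeta\neq1$ of $\epsilon$. Let $\Omega$ be the set of $z=(v,W)\in\fs\times\fq_0$ such that $|\operatorname{Im}\lambda|<\delta$ for all eigenvalues $\lambda$ of $\ad W$. It is open, $K_0$-invariant, and star-shaped about the origin. Mostow's decomposition defines analytic maps $s_j:\Omega\to\fp\cap\fh_j$ and $f_j:\Omega\to\fp_j$ by
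\begin{equation}\label{sf}
e^vo=e^{s_1}e^{f_1}o=e^We^{s_2}e^{f_2}o .
\end{equation}
They are $K_0$-equivariant and vanish at the origin. The linear parts of $f_1$ and $f_2$ are
\[ \ell_1(z)=\pr_1v,\qquad \ell_2(z)=\pr_2(v-W). \]

For a subspace $V\subseteq\fg$, let $\I(V)$ be the space of analytic maps $\Omega\times\R\to V$ which vanish on $\{0\}\times\R$. The coordinate on $\R$ is an auxiliary parameter, called $r$, and maps on $\Omega$ are regarded as constant in $r$. Define
\[ \M=\I(\fh_1)+e^W.\I(\fh_2)+e^v.\I(\fk). \]
The three summands consist of infinitesimal motions of $x=e^vo$ which preserve $\rho_1(x)$, preserve $\rho_2(e^{-W}x)$, and fix $x$, respectively. The space $\M$ is stable under integration over $r\in[0,1]$.

\begin{lemma}\label{elementary}
$\M$ contains $\I(\fq_0^\perp)$ and $[W,\I(\fg)]$.
\end{lemma}

\begin{proof}
The identity
\[ (1-\gamma_W)A=(1+\tau_1)A-e^W.(1+\tau_2)(e^{-W}.\tau_1A) \]
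shows that $(1-\gamma_W)\I(\fg)\subseteq\M$. By the choice of $\delta$, the operator $1-\gamma_W$ is invertible on $\fg'$. Hence $\I(\fg')\subseteq\M$. Since $\fq_0^\perp=\fh_0+\fg'$ and $\fh_0\subseteq\fh_1$, the first claim follows. On $\fg_0$ we have $\ad W=(1-\gamma_W)\chi(\ad W)$, where $\chi(w)=w/(1-e^{2w})$ is holomorphic for $|\operatorname{Im}w|<\pi$. Together with $[W,\fg']\subseteq\fg'$ this gives the second claim.
\end{proof}

Every entire function $\phi$ can be written as
\begin{equation}\label{even}
\phi(w)=a(w)+e^wb(w),\qquad b(w)=\frac{\phi(w)-\phi(-w)}{2\sinh w},
\end{equation}
where $a$ and $b$ are even and holomorphic near the real axis. For $u\in\fp$ the operator $\ad u$ is symmetric. Therefore $a(\ad u)$ and $b(\ad u)$ are defined and depend analytically on $u$. Being even functions of $\ad u$, they preserve $\fk$.

We call an analytic map $g:\Omega\times\R\to G$ \emph{admissible} if $g.\I(\fk)\subseteq\M$. This property depends only on the map $go$ into $G/K$. By definition $e^v$ is admissible. We now show that the same holds along the two paths from $o$ to $e^vo$ provided by \eqref{sf}.

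\begin{lemma}\label{paths}
The constant map $1$ and the five maps
\begin{equation}\label{five}
e^{rs_1},\quad e^{s_1}e^{rf_1};\qquad\quad e^{rW},\quad e^We^{rs_2},\quad e^We^{s_2}e^{rf_2}
\end{equation}
are admissible.
\end{lemma}

\begin{proof}
Throughout, let $A\in\I(\fk)$.

(1) \emph{The map $1$.} Let $P$ be the orthogonal projection onto $\fq_0$. It commutes with $\theta$. The operator $\ad v\coth\ad v$ is positive definite and preserves $\fk$. Hence $L(v)=P\circ\ad v\coth\ad v$ is an invertible operator on $\fk\cap\fq_0$. Put $B=L(v)^{-1}PA$ and
\[ A'=e^v.\Bigl(\frac{\ad v}{\sinh\ad v}B\Bigr)=(\ad v\coth\ad v)B+[v,B] . \]
Then $A'\in e^v.\I(\fk)$. For $Q\in\fq_0$ we have $\kappa([v,B],Q)=\kappa(v,[B,Q])=0$, because $[\fq_0,\fq_0]\subseteq\fh_0$ and $v\in\fs$ is orthogonal to $\fh_0$. Thus $P[v,B]=0$ and $PA'=PA$. By Lemma \ref{elementary}, $A-A'\in\M$, and so $A\in\M$.

(2) \emph{The maps $e^{rW}$ and $e^W$.} We have
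\[ e^{rW}.A=A+\Bigl[W,\frac{e^{r\ad W}-1}{\ad W}A\Bigr] , \]
which lies in $\M$ by (1) and Lemma \ref{elementary}. The same formula with $1$ in place of $r$ applies to $e^W$.

(3) \emph{The maps $g_1=e^{s_1}$ and $g_2=e^We^{s_2}$.} By \eqref{sf}, $g_je^{f_j}$ is admissible. Moreover $g_j.\I(\fh_j)\subseteq\M$. Write $A=A_++A_-$ with $A_+\in\I(\fk\cap\fh_j)$ and $A_-\in\I(\fk\cap\fq_j)$. Then
\[ A=\bigl(A_+-\tanh(\ad f_j)A_-\bigr)+e^{f_j}.(\cosh\ad f_j)^{-1}A_- . \]
The first term is in $\I(\fh_j)$, since $f_j$ and $A_-$ have values in $\fq_j$ and $\tanh$ is odd. The second is in $e^{f_j}.\I(\fk)$. Hence $g_j.A\in\M$.

(4) \emph{Geodesic segments.} Suppose that $u:\Omega\to\fp$ is analytic and that $g$ and $ge^u$ are admissible. Formula \eqref{even} for $\phi(w)=e^{rw}$ gives
\[ ge^{ru}.A=g.\,a(\ad u)A+ge^u.\,b(\ad u)A\in\M , \]
since $a$ and $b$ are analytic in $r$ as well. By (1)--(3) this applies to the four remaining maps in \eqref{five}.
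\end{proof}

\begin{lemma}\label{closing}
Put $T_1=e^{s_1}.f_1$ and $T_2=e^We^{s_2}.f_2$. Then $T_1-T_2-W\in\M$.
\end{lemma}

\begin{proof}
Let $g$ be one of the maps \eqref{five}, and let a dot denote $\partial/\partial r$. The derivative $\dot gg^{-1}$ does not depend on $r$. In the five cases it equals $s_1$, $T_1$, $W$, $e^W.s_2$ and $T_2$. Write $g=e^uk$ according to the Cartan decomposition. Then $u\in\I(\fp)$, $\dot kk^{-1}\in\I(\fk)$, and
\[ \dot gg^{-1}=\frac{e^{\ad u}-1}{\ad u}\,\dot u+e^u.(\dot kk^{-1})=\dot u+\phi(\ad u)[u,\dot u]+e^u.(\dot kk^{-1}), \]
where $\phi(w)=(e^w-1-w)/w^2$. We have $[u,\dot u]\in\I(\fk)$. By \eqref{even}, the last two terms therefore lie in $\I(\fk)+e^u.\I(\fk)$, and this space is contained in $\M$ by Lemma \ref{paths}. Integrating over $r$ we obtain
\[ \dot gg^{-1}\equiv u|_{r=1}-u|_{r=0}\pmod\M . \]
Along each of the two paths, $u$ runs from $0$ to $v$. Summation gives
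\[ s_1+T_1\equiv v\equiv W+e^W.s_2+T_2\pmod\M . \]
Since $s_1$ and $e^W.s_2$ belong to $\M$, the lemma follows.
\end{proof}

We can now construct the dilation.

\begin{prop}\label{field}
There are analytic $K_0$-equivariant maps $\E:\Omega\to\fs\times\fq_0$, $C:\Omega\to\fh_0$ and $B_j:\Omega\to\fk_j$, all vanishing at the origin, with the following properties.
\begin{enumerate}
\item The $\fq_0$-component of $\E(v,W)$ is $W+[C,W]$.
\item $df_j(\E)=f_j+[B_j,f_j]$ for $j=1,2$.
\item $\E(z)=z+O(|z|^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $A\in\fg$ and $y\in G/K$, let $A_y$ be the velocity of $t\mapsto e^{tA}y$ at $t=0$. At a point $y=e^se^fo$ with $s\in\fp\cap\fh_j$ and $f\in\fp_j$, we have
\begin{equation}\label{dnu}
d\nu_j((e^s.f)_y)=f,\qquad d\nu_j(A_y)=[B(s,A),f]\quad(A\in\fh_j),
\end{equation}
where $B(s,A)\in\fk_j$ is analytic in $s$ and linear in $A$. The first formula is clear. For the second, write $e^{tA}e^s=e^{s(t)}k(t)$ with $s(t)\in\fp\cap\fh_j$ and $k(t)\in K_j$, and note that $\nu_j(e^{tA}y)=k(t).f$.

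By Lemma \ref{closing}, evaluated at $r=0$, there are analytic maps $A_1,A_2,A_3$ from $\Omega$ to $\fh_1,\fh_2,\fk$, vanishing at the origin, such that
\[ \xi:=T_1+A_1=W+T_2+e^W.A_2+e^v.A_3 . \]
The maps $f_1,f_2$ are the restrictions to $x=e^vo$ of
\[ F_1(x,W)=\nu_1(x),\qquad F_2(x,W)=\nu_2(e^{-W}x), \]
which are defined on $G/K\times\fq_0$. Let $(x,W)$ move with velocity $(\xi_x,W)$. Then $x$ has velocity $(e^{s_1}.f_1+A_1)_x$. The point $y=e^{-W}x$ has velocity
\[ (e^{-W}.(\xi-W))_y=(e^{s_2}.f_2+A_2)_y , \]
because $e^{-W}e^v.A_3$ vanishes at $y$. By \eqref{dnu}, the derivative of $F_j$ is $f_j+[B_j',f_j]$, where $B_j':\Omega\to\fk_j$ is analytic and vanishes at the origin.

By Mostow's decomposition there is a unique $C\in\fp\cap\fh_0$ such that $(\xi+C)_x$ is tangent to the submanifold $\exp(\fs)o$. It is analytic on $\Omega$ and vanishes at the origin. If $(x,W)$ moves with velocity $(C_x,[C,W])$, then $x$ and $y$ have velocities $C_x$ and $C_y$. As $C\in\fh_1\cap\fh_2$, formula \eqref{dnu} shows that the derivative of $F_j$ is $[B_j'',f_j]$, with $B_j''$ of the same kind as $B_j'$. Hence $((\xi+C)_x,W+[C,W])$ defines a vector field $\E$ on $\Omega$ which satisfies (1) and (2) with $B_j=B_j'+B_j''$. Both conditions are affine in $(\E,C,B_1,B_2)$, so averaging over $K_0$ makes these maps equivariant.

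Let $\E_1$ be the linear part of $\E$. The first order terms of (1) and (2) say that $\E_1z$ and $z$ have the same $\fq_0$-component and the same images under $\ell_1$ and $\ell_2$. Since $(\pr_1,\pr_2)$ is injective on $\fs$, this forces $\E_1z=z$.
\end{proof}

The next estimate takes the place of compactness.

\begin{lemma}\label{bound}
For each $R>0$ there is $c>0$ with the following property. Let $0<\varepsilon\leq R$ and $z=(v,W)\in\Omega$. If $|f_1(z)|,|f_2(z)|\leq\varepsilon$ and all eigenvalues of $\ad W$ lie in $[-\varepsilon,\varepsilon]$, then $|z|\leq c\,\varepsilon$.
\end{lemma}

\begin{proof}
The implied constants below may depend on $R$. The point $x=e^vo$ lies within distance $\varepsilon$ of the fixed point sets of $\tau_1$ and $\tau_2^{\exp W}$. Hence $d(x,\gamma_Wx)\leq4\varepsilon$. It follows that $\gamma=e^{-\ad v}\gamma_We^{\ad v}$ is the product of an operator $e^{\ad S}$, where $S\in\fp$ and $|S|\leq4\varepsilon$, and an orthogonal operator. With $n=\dim\fg$ we get
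\[ \tr\gamma\gamma^*=\tr e^{2\ad S}=n+O(\varepsilon^2), \]
since $\tr\ad S=0$.

Choose an orthonormal basis of $\fg_\C$ in which $\gamma$ is upper triangular. The diagonal entries are $\zeta_ie^{2\lambda_i}$, where the $\zeta_i$ are the eigenvalues of $\epsilon$ and the $\lambda_i$ those of $\ad W$. As $\sum\lambda_i=0$, the squared moduli of these entries have sum at least $n$. The entries above the diagonal are therefore $O(\varepsilon)$, and
\[ \gamma=D+O(\varepsilon),\qquad D=\operatorname{diag}(\zeta_i). \]
Let $\psi$ be the holomorphic function, defined near the finitely many rays $\R_{>0}\zeta_i$, with $\psi(\zeta_ie^w)=w$ for real $w$. Then $\psi(\gamma)=2\ad(e^{-v}.W)$ and $\psi(D)=0$. The segment from $D$ to $\gamma$ lies in a fixed compact set of triangular matrices with eigenvalues on these rays. On that set the matrix function $\psi$ has bounded derivative. Hence
\[ |e^{-v}.W|=O(\varepsilon). \]

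The path $t\mapsto e^{-tW}x$ has speed at most $|e^{-v}.W|$. Thus
\[ d(x,H_2o)\leq d(x,e^{-W}x)+|f_2|=O(\varepsilon), \]
and also $d(x,H_1o)\leq\varepsilon$. Since $G/K$ has non-positive curvature, $d(e^vo,e^so)\geq|v-s|$ for $s\in\fp$. So $|\pr_jv|\leq d(x,H_jo)$. The injectivity of $(\pr_1,\pr_2)$ on $\fs$ gives $|v|=O(\varepsilon)$, and then $|W|=O(\varepsilon)$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lin}]
Define
\begin{gather*}
f_j^t(z)=t^{-1}f_j(tz),\qquad B_j^t(z)=t^{-1}B_j(tz),\qquad C^t(z)=t^{-1}C(tz),\\
V^t(z)=t^{-2}(\E(tz)-tz).
\end{gather*}
By Proposition \ref{field} these maps extend analytically to a neighborhood of $[0,1]\times\Omega$. We have $f_j^0=\ell_j$ and $f_j^1=f_j$. The $\fq_0$-component of $V^t$ is $[C^t,W]$, and
\begin{equation}\label{moser}
\partial_tf_j^t+df_j^t(V^t)=t^{-2}\bigl(df_j(\E)-f_j\bigr)(tz)=[B_j^t,f_j^t].
\end{equation}
On $H_0\times\fs$ put $z=(v,h^{-1}.Z)\in\Omega$, and consider the differential equation
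\[ h^{-1}\frac{dh}{dt}=-C^t(z),\qquad \frac{dv}{dt}=\text{the $\fs$-component of }V^t(z). \]
For every solution, $z(t)$ is an integral curve of $V^t$. By \eqref{moser}, $f_j^t(z(t))$ stays in one $K_j$-orbit.

Every solution extends to all of $[0,1]$. Indeed, let $R>0$ bound the two constants $|f_j^t(z(t))|$ and the moduli of the eigenvalues of $\ad Z$. Lemma \ref{bound}, applied to $tz(t)$ with $\varepsilon=tR$, gives $|z(t)|\leq cR$ for $0<t\leq1$. The closure of $\fs\times H_0.Z$ is contained in $\Omega$, because the eigenvalues of $\ad W$ are real on it. So $z(t)$ stays in a compact subset of $\Omega$. Then $C^t(z(t))$ is bounded, and $h(t)$ stays in a compact set too.

The flow from $t=0$ to $t=1$ is thus an analytic diffeomorphism of $H_0\times\fs$. It commutes with the action $(h,v)\mapsto(hk^{-1},k.v)$ of $K_0$, and so induces an analytic diffeomorphism $\Psi$ of $G/K$. Since $H_0\subseteq H_1\cap H_2$, we have
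\[ \rho_1(he^vo)=[f_1(z)],\qquad \rho_2(e^{-Z}he^vo)=[f_2(z)] . \]
Now \eqref{model} follows from $[f_j(z(1))]=[\ell_j(z(0))]$.

It remains to find the image of the right hand sides in \eqref{model}. The injective map $(\pr_1,\pr_2)$ sends $\fs$ into $\{(u_1,u_2)\in\fp_1\times\fp_2:\pr_0u_1=\pr_0u_2\}$. Both spaces have dimension $\dim\fp_1+\dim\fp_2-\dim\fp_0$, so the map is onto. For $W\in\fq_0$ we have $\pr_2W=\pr_0W$. Hence $(u_1,u_2)=(\pr_1v,\pr_2(v-W))$ for some $v\in\fs$ if and only if $\pr_0(u_1-u_2)=\pr_0W$. Letting $u_j$ run through $K_j.X_j$ and $W$ through $H_0.Z$ gives \eqref{criterion}.
\end{proof}

\section{Symplectic convexity}\label{sympl}

We now treat the two sets in \eqref{criterion} separately. Each of them is the image of a Lagrangian submanifold under a moment map. The result we need is the following theorem of O'Shea and Sjamaar, which builds on \cite{Ki,HNP,S}.

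\begin{theorem}[{\cite[Theorem 3.1]{OS}}]\label{os}
Let $L$ be a compact connected Lie group with an involution $\theta$, and identify $\fl^*$ with $\fl$ by an inner product invariant under $L$ and $\theta$. Let $M$ be a connected Hamiltonian $L$-manifold with proper moment map $\Phi$. Let $\iota$ be an antisymplectic involution of $M$ with $\Phi\circ\iota=-\theta\circ\Phi$ and $M^\iota\neq\emptyset$. Then
\[ \Phi(M^\iota)=\Phi(M)\cap\fl^{-\theta}, \]
and this set meets a closed restricted Weyl chamber in $\fl^{-\theta}$ in a closed, convex, locally polyhedral set.
\end{theorem}

We will also use that, for $\lambda\in\fl^{-\theta}$,
\begin{equation}\label{realorbit}
L.\lambda\cap\fl^{-\theta}=(L^\theta)^\circ.\lambda ,
\end{equation}
where the circle denotes the identity component \cite[Example 2.9]{OS}.

Extend $\theta,\tau_1,\tau_2$ and $\kappa$ complex linearly to $\fg_\C$. For $j=0,1,2$, let $U_j$ be the analytic subgroup of $\Int(\fg_\C)$ with Lie algebra
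\[ \fu_j=\fk_j+i\fp_j . \]
Here $\fu_1$ and $\fu_2$ are the fixed point algebras of $\theta\tau_1$ and $\theta\tau_2$ in the compact form $\fk+i\fp$, and $\fu_0=\fu_1\cap\fu_2$. So the groups $U_j$ are compact. The involution $\theta$ acts on them, and $(U_j^\theta)^\circ=\Ad(K_j)$. We use $-\kappa$ to identify Lie algebras with their duals.

\begin{prop}\label{branching}
For $X_j\in\fp_j$ one has
\[ X_0\in\pr_0(K_1.X_1-K_2.X_2)\iff iX_0\in\pr_{\fu_0}(U_1.iX_1-U_2.iX_2). \]
The set $\B$ of triples $(X_0,X_1,X_2)\in\fc_0\times\fc_1\times\fc_2$ with this property is a convex polyhedral cone.
\end{prop}

\begin{proof}
Apply Theorem \ref{os} to the diagonal action of $U_0$ on $M=U_1.iX_1\times U_2.(-iX_2)$, with $\iota=-\theta$ in both factors. The moment map is the sum of the projections to $\fu_0$, and $M^\iota=K_1.iX_1\times K_2.(-iX_2)$ by \eqref{realorbit}. This gives the equivalence.

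For compact connected groups $L\subseteq\tilde L$, the pairs $(\lambda,\tilde\lambda)$ of dominant elements with $\lambda\in\pr_\fl(\tilde L.\tilde\lambda)$ form a convex polyhedral cone \cite{S,BS}. Take $L=U_0$ and $\tilde L=U_1\times U_2$, with positive chambers containing $i\fc_0$ and $i\fc_1\times(-i\fc_2)$. Then $\B$ is the preimage of that cone under a linear map.
\end{proof}

The second set is related to the projection of an elliptic coadjoint orbit to a maximal compact subalgebra. Such projections were studied in \cite{DHV,HNP}.

\begin{prop}\label{elliptic}
For $Z\in\fp_0$, the set $\Pi(Z)=\pr_0(H_0.Z)\cap\fc_0$ is a convex polyhedron.
\end{prop}

\begin{proof}
Let $G^c\subseteq\Int(\fg_\C)$ be the analytic subgroup with Lie algebra $\fg^c=\fh_0+i\fq_0$. It is reductive, with Cartan decomposition $G^c=U_0\exp\fm$, where $\fm=\fp\cap\fh_0+i(\fk\cap\fq_0)$. The form $\kappa$ is real on $\fg^c$, negative definite on $\fu_0$ and positive definite on $\fm$.

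The coadjoint orbit $M=G^c.iZ$ is closed, since $iZ$ is semisimple. The moment map $\Phi$ for $U_0$ is the projection to $\fu_0$ along $\fm$. It is proper, because $M$ is closed and $\kappa(\xi,\xi)$ is constant for $\xi\in M$. The map $\iota=-\tau_1$ fixes $iZ$, and so defines an antisymplectic involution of $M$. On $\fu_0$ the involutions $\tau_1$ and $\theta$ agree, whence $\Phi\circ\iota=-\theta\circ\Phi$.

We claim that $M^\iota=M\cap i\fq_0$ is the single orbit $H_0.iZ$. Let $iW\in M$ with $W\in\fq_0$. Then $\ad W$ is diagonalizable over $\R$. By Lemma \ref{normal}(a), applied to $\tau_1$ and $\tau_2$, we may conjugate $W$ by $H_0$ and assume that $W\in\fp_0$. Write $iW=ue^Y.iZ$ with $u\in U_0$ and $Y\in\fm$. The $\fm$-component of $e^Y.iZ$ is $\sinh(\ad Y)iZ$, and it must vanish. Since $\ad Y$ is diagonalizable over $\R$, this gives $[Y,Z]=0$. So $iW\in U_0.iZ$, and $W\in K_0.Z$ by \eqref{realorbit}. This proves the claim.

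Now $\Phi(M^\iota)=i\pr_0(H_0.Z)$, and Theorem \ref{os} shows that $\Pi(Z)$ is closed, convex and locally polyhedral. It is also semialgebraic, as $\Ad(H_0)$ is the identity component of a real algebraic group. The smooth part of its relative boundary therefore has finitely many connected components. These are the relative interiors of the facets, so $\Pi(Z)$ is a polyhedron.
\end{proof}

The following description of $\Delta(e^Z)$, together with Lemma \ref{normal}(b), proves Theorem \ref{convex}.

\begin{theorem}\label{final}
Let $Z\in\fp_0$. Then $\Delta(e^Z)$ is the convex polyhedron
\begin{equation}\label{delta}
\Delta(e^Z)=\{(X_1,X_2):\ (X_0,X_1,X_2)\in\B\ \text{ for some }X_0\in\Pi(Z)\}.
\end{equation}
\end{theorem}

\begin{proof}
Both sets in \eqref{criterion} are $K_0$-invariant. Hence they meet if and only if they meet in $\fc_0$, which gives \eqref{delta}. By Propositions \ref{branching} and \ref{elliptic}, the right hand side is a linear projection of the polyhedron $\B\cap(\Pi(Z)\times\fc_1\times\fc_2)$.
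\end{proof}

\begin{proof}[Proof of Corollary \ref{horn}]
Take $\tau_1=\tau$ and $\tau_2=\theta$. Then $H_0=K_1=K\cap H$, $H_2=K$, and $\fq_0=\fp_0=\fp\cap\fq$. Part (1) is \eqref{criterion} with $X_1=X$ and $X_2=-Y$, combined with Proposition \ref{branching}. For part (2), note that $\rho_2$ is the Cartan projection. The set in question is
\[ \rho_2(g_1Hg_2o)=\{X_2:(\rho_1(g_2o),X_2)\in\Delta(g_1^{-1})\}. \]
Since $\fq_2=\fp$, the element $Z$ in Lemma \ref{normal}(b) always lies in $\fp$. So $\Delta(g_1^{-1})$ is a convex polyhedron by Theorem \ref{final}, and the same holds for its slices.
\end{proof}

\begin{remark}
By Proposition \ref{branching}, the cone in Corollary \ref{horn}(1) is a linear section of a branching cone for compact groups. A complete list of inequalities for it is therefore given by the Schubert calculus of \cite{BS}.
\end{remark}

\begin{remark}
Formula \eqref{delta} holds, with the same proof, for every $Z\in\fq_0$ such that $\ad Z$ has real eigenvalues. Hence $\Delta(e^Z)$ is convex whenever $\pr_0(H_0.Z)\cap\fc_0$ is. If $Z$ is not semisimple, the orbit $G^c.iZ$ is not closed and Theorem \ref{os} does not apply. For these double cosets we obtain the exact criterion \eqref{criterion}, but we do not prove convexity.
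\end{remark}

\section{Symplectic eigenvalues}\label{matrices}

By Williamson's theorem, a real positive definite matrix $A$ of size $2n$ can be written as $h\operatorname{diag}(d,d)h^T$, with $h\in Sp_{2n}(\R)$ and a unique $d=(d_1\geq\dots\geq d_n>0)$. The $d_j$ are the symplectic eigenvalues of $A$. Bhatia and Jain \cite{BJ} found inequalities between them and the ordinary eigenvalues. The symmetric space $SL_{2n}(\R)/Sp_{2n}(\R)$ yields all such relations. Since both kinds of eigenvalues are homogeneous in $A$, we may assume that they are at least $1$.

\begin{theorem}
Let $\lambda_1\geq\dots\geq\lambda_{2n}\geq1$ and $d_1\geq\dots\geq d_n\geq1$. The following are equivalent.
\begin{enumerate}
\item There is a real positive definite matrix with eigenvalues $\lambda_j$ and symplectic eigenvalues $d_j$.
\item There are two Hermitian matrices of size $2n$, both with spectrum
\[ (\log d_1,\dots,\log d_n,0,\dots,0), \]
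whose sum has eigenvalues $\log\lambda_j$.
\end{enumerate}
Thus (1) is characterized by the equation $\prod\lambda_j=\prod d_j^2$ and Horn's inequalities \cite{F} for the three spectra in (2).
\end{theorem}

\begin{proof}
We show that both statements are equivalent to the following one.
\begin{enumerate}
\item[(3)] There is a Hermitian matrix $S$ with eigenvalues $\log\lambda_j$ whose two diagonal blocks of size $n$ both have eigenvalues $\log d_j$.
\end{enumerate}
Statements (1) and (3) both imply $\prod\lambda_j=\prod d_j^2$, and both are unchanged if $\lambda$ and $d$ are multiplied by a common positive factor. To compare them we may therefore rescale so that both products equal $1$.

Let $G=SL_{2n}(\R)$ and $\tau_2=\theta$, and let $\tau_1(g)=J(g^T)^{-1}J^{-1}$, where $J$ is the standard complex structure on $\R^{2n}$. Then $H_1=Sp_{2n}(\R)$ and $\theta\tau_1=\Ad(J)$. Identify $go$ with $A=gg^T$. The matrix $2\rho_2(A)$ has as eigenvalues the logarithms of the eigenvalues of $A$. The matrix $2\rho_1(A)$ commutes with $J$, and on each of the two eigenspaces of $J$ in $\C^{2n}$ its eigenvalues are the logarithms of the symplectic eigenvalues of $A$. By Theorem \ref{lin} with $Z=0$ and Proposition \ref{branching},
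\[ (X_1,X_2)\in\Delta(1)\iff iX_1\in\pr_{\fu_1}(SU(2n).iX_2). \]
Here $\fu_1$ is the centralizer of $J$ in $\mathfrak{su}(2n)$. It consists of the matrices that are block diagonal with respect to the eigenspaces of $J$. Hence (1) is equivalent to (3).

The equivalence of (2) and (3) is an observation of Li and Poon \cite{LP}. In the normalization of the theorem, $S$ is positive semidefinite. Write $S=R^*R$ and $R=(R_1\ R_2)$, with blocks of size $2n\times n$. Then $S$ has diagonal blocks $R_j^*R_j$, and it has the same spectrum as $RR^*=R_1R_1^*+R_2R_2^*$. The spectrum of $R_jR_j^*$ is that of $R_j^*R_j$ together with $n$ zeros, so (3) implies (2). Conversely, the two matrices in (2) can be written as $R_jR_j^*$, and then $S=R^*R$ satisfies (3).
\end{proof}

\end{document}
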